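\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem*{thma}{Theorem~A}
\newtheorem*{thmb}{Theorem~B}
\newtheorem*{corc}{Corollary~C}
\newtheorem*{cord}{Corollary~D}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\textit{#1}}:\,}

\begin{document}

\title[Holomorphic Lefschetz fibrations up to the BMY line]
{Holomorphic Lefschetz fibrations up to the Bogomolov--Miyaoka--Yau line}
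\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every sufficiently large genus we construct holomorphic Lefschetz fibrations over $\CP^1$ with any prescribed signature and any spin type allowed by Rokhlin's theorem. This answers a question of Baykur and Hamada. More generally, we realize all large admissible pairs of Chern numbers with $(6+\epsilon)\chi_h\le c_1^2\le(9-\epsilon)\chi_h$ by such fibrations, with any projective fundamental group. The constant $9$ is optimal. As an application, every simply-connected $4$--manifold in this range is homeomorphic to a holomorphic Lefschetz fibration over $\CP^1$.
\end{abstract}

\maketitle

\section{Introduction}

Lefschetz fibrations over the $2$--sphere came to topology from algebraic geometry, and by the theorems of Donaldson and Gompf \cite{Donaldson, GompfStipsicz} they describe all closed symplectic $4$--manifolds up to blow-ups. For two decades their signatures were expected never to be positive; see \cite{Ozbagci} and the history in \cite{BH}. Baykur and Hamada \cite{BH} disproved this by writing down monodromy factorizations with every signature. Their basic building block is not homotopy equivalent to a complex surface, and at the end of \cite[Section~4]{BH} they ask whether arbitrary signatures also occur for \emph{holomorphic} Lefschetz fibrations over $\CP^1$. We show that they do:

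\begin{thma}
There is a $g_0$ such that for every $g\ge g_0$ and every $\sigma\in\Z$ there are infinitely many holomorphic genus--$g$ Lefschetz fibrations over $\CP^1$ whose total spaces are simply-connected minimal surfaces of signature $\sigma$. They can be taken to be non-spin, and also to be spin if $16$ divides $\sigma$.
\end{thma}

We use the strict definition throughout, so each singular fiber has exactly one node. A smooth fibration can be perturbed to have this property, but a holomorphic one in general cannot. The familiar surfaces of positive signature are Galois covers, and their natural fibrations have multiple components or whole orbits of nodes in one fiber. Indeed, Baykur and Hamada point out that the positive signature fibrations of \cite{PPX}, which had been taken to be Lefschetz, appear always to have multiple fibers. Over bases of positive genus there are holomorphic Lefschetz fibrations even on ball quotients; see \cite{BSS}.

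Theorem~A is one slice of a result on geography. Call a group \emph{projective} if it is the fundamental group of a smooth complex projective variety. Recall that $\chi_h=\frac14(\eu+\sigma)$ is an integer for a complex surface, and that $c_1^2=2\eu+3\sigma$.

\begin{thmb}
Let $\Gamma$ be a projective group and let $\epsilon>0$. For every sufficiently large $g$ there is an $e_0$ with the following property. If $e\ge e_0$ and $\sigma$ are integers with
\[ e+\sigma\equiv 0 \pmod 4 \qquad\text{and}\qquad |\sigma|\le\bigl(\tfrac13-\epsilon\bigr)\,e, \]
then there is a holomorphic genus--$g$ Lefschetz fibration $X\to\CP^1$ with irreducible fibers, where $X$ is a minimal surface of general type with $\eu(X)=e$, $\sigma(X)=\sigma$ and $\pi_1(X)\cong\Gamma$. The surface $X$ can be taken to be non-spin, and also to be spin if $16$ divides $\sigma$.
\end{thmb}

The sector $|\sigma|<\frac13\eu$ is the sector $6\chi_h<c_1^2<9\chi_h$. By the Bogomolov--Miyaoka--Yau (BMY) inequality \cite{Miyaoka, Yau}, its upper edge cannot be moved. Thus for non-negative signature, carrying a Lefschetz fibration over $\CP^1$ places asymptotically no restriction on the Chern numbers, the spin type or the fundamental group of a surface of general type. For trivial $\Gamma$, the theorems of Freedman and Wall give:

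\begin{corc}
Let $\epsilon>0$ and let $g$ be sufficiently large. Every closed smooth oriented simply-connected $4$--manifold with odd $b_2^+$, with $|\sigma|\le(\frac13-\epsilon)\,\eu$, and with $\eu$ sufficiently large, is homeomorphic to a holomorphic genus--$g$ Lefschetz fibration over $\CP^1$. This applies to $\#_m(S^2\times S^2)$ and $\#_m(\CP^2\#\CPb)$ for all large odd $m$. Moreover, every closed smooth oriented simply-connected $4$--manifold is stably diffeomorphic to such a fibration.
\end{corc}

The statements about $\#_m(S^2\times S^2)$ and about stable diffeomorphism were proved for symplectic fibrations in \cite{BH}. Theorem~B can also be read in terms of the \emph{slope} $K_f^2/\chi_f$ of a fibration $f$ over $\CP^1$, where $K_f^2=c_1^2+8(g-1)$ and $\chi_f=\chi_h+g-1$.

\begin{cord}
Every rational number in $(6,9)$ is the slope of a simply-connected holomorphic Lefschetz fibration over $\CP^1$ of each sufficiently large genus. The supremum of the slopes of holomorphic Lefschetz fibrations of genus at least two over $\CP^1$ is $9$, and it is not attained.
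\end{cord}

Without the fibration, the geography of simply-connected surfaces goes back to Persson \cite{Persson}. The first examples of positive signature are due to Moishezon and Teicher \cite{MT}. Chen \cite{Chen} filled part of the positive signature region, and Persson, Peters and Xiao \cite{PPX} treated spin surfaces. Roulleau and Urz\'ua \cite{RU} proved that the ratios $c_1^2/c_2$ of simply-connected surfaces are dense in $[2,3]$, and Troncoso and Urz\'ua \cite{TU} proved density in $[1,3]$ for any projective group. The latter interval is our sector, and Theorem~B passes from density of the ratios to the individual lattice points. More recently, Fushida-Hardy, Harris and Park \cite{FHP} used the surfaces of \cite{RU} to build spin symplectic $4$--manifolds near the BMY line, and Baykur \cite{Baykur}, and independently Szab\'o, found complex surfaces homeomorphic to $\#_{23}(S^2\times S^2)$. We use none of these surfaces.

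Our fibrations are general complete intersections in $V\times\CP^1$ for a suitable projective variety $V$, so they are Lefschetz for free. The difficulty is that cutting by very ample divisors lowers the signature. We need a $V$ of prescribed fundamental group whose characteristic classes behave like those of a ball quotient, and which has very ample divisors that are negligible next to its canonical class. We start with a ball quotient $Z$ of Hirzebruch \cite{Hirzebruch} and embed it in an abelian variety $J$. Multiplication maps of $J$ then give very small polarizations of $Z\times J$; this is the device used by Pardini \cite{Pardini} to prove the Severi inequality. All these polarizations descend to the quotient by one fixed finite group. As in the Godeaux--Serre construction \cite{Serre}, a general surface in the quotient misses the fixed points and has a large fundamental group. We force the surface through finitely many fixed points, which kills that group at a bounded cost. Finally, assigned multiple points let us hit the genus, Euler characteristic and signature exactly.

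The price of this method is size. We have not computed $g_0$, and it is far larger than the genus $9$ of \cite{BH}. Our results leave the holomorphic problem open in small genus.

Section~2 contains the general facts on complete intersections. The variety $V$ is built in Section~3. We prove Theorems~A and~B in Section~4, and the two corollaries in Section~5.

\medskip
\noindent\textit{Conventions:} Varieties are complex and irreducible. A holomorphic Lefschetz fibration is a morphism $f\colon X\to\CP^1$ from a smooth projective surface, with connected fibers and a non-empty set of critical points, all non-degenerate and in distinct fibers, such that no fiber contains an exceptional curve. If $f$ has genus $g$ and $n$ critical points, then $\eu(X)=n-4(g-1)$. We write line bundles additively, identify them with their first Chern classes in formulas, and omit obvious pull-backs. A congruence mod~$2$ between line bundles is an equality in $H^2(\,\cdot\,;\Z_2)$. Two $4$--manifolds are stably diffeomorphic if they become diffeomorphic after connected sums with possibly different numbers of copies of $S^2\times S^2$.

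\section{Lefschetz fibrations on complete intersections}

In this section we describe our fibrations, compute their invariants, and record how the invariants change when we assign a multiple point.

Call a projective variety $V$ of dimension $d\ge2$ \emph{admissible} if it has only quotient singularities and its singular locus has codimension at least $3$. Let $V_\reg$ be its smooth locus. Since $V$ is a rational homology manifold, $H^k(V;\Q)\to H^k(V_\reg;\Q)$ is an isomorphism for $k\le4$. We can therefore regard $K_V$, $c_2(V)$ and $p_1(V)$ as rational classes on $V$.

Let $L_1,\dots,L_{d-1}$ be very ample line bundles on $V$. Let $T=TV-\bigoplus_i L_i$, a virtual bundle on $V_\reg$, and put $\Pi_i=\prod_{j\ne i}L_j$. We define $g$ and the vectors $v_i=(n_i,\sigma_i)$ by
\begin{equation}\label{invariants}
\begin{aligned}
2g-2&=-c_1(T)\,L_1\cdots L_{d-1},\\
n_i&=\bigl(c_2(T)-c_1(T)L_i+L_i^2\bigr)\,\Pi_i,\\
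3\sigma_i&=\bigl(p_1(T)-2L_i^2\bigr)\,\Pi_i.
\end{aligned}
\end{equation}
With $L=\sum_i L_i$, we have
\begin{equation}\label{classes}
\begin{gathered}
-c_1(T)=K_V+L,\qquad p_1(T)=p_1(V)-\textstyle\sum_i L_i^2,\\
c_2(T)=c_2(V)+K_VL+\tfrac12\bigl(L^2+\textstyle\sum_i L_i^2\bigr).
\end{gathered}
\end{equation}

\begin{prop}\label{CI}
Assume that $g\ge2$ and $g>b_1(V_\reg)$. Let $m_1,\dots,m_{d-1}$ be positive integers, and let $X\subset V\times\CP^1$ be the common zero locus of general sections of the bundles $L_i\boxtimes\OO(m_i)$. Then:
\begin{enumerate}[label=(\roman*)]
\item $X$ is a smooth connected surface with $\pi_1(X)\cong\pi_1(V_\reg)$;
\item the projection $f\colon X\to\CP^1$ is a holomorphic genus--$g$ Lefschetz fibration with irreducible fibers;
\item if $f$ has $n$ critical points, then $(n,\sigma(X))=\sum_i m_iv_i$;
\item if $K_V+L\equiv0$ mod $2$ on $V_\reg$ and $\sum_i m_i$ is even, then $X$ is spin.
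\end{enumerate}
\end{prop}

\begin{proof}
The singular locus of $V\times\CP^1$ has dimension at most $d-2$, so $X$ misses it, and $X$ is smooth by Bertini's theorem. A general hyperplane section of a smooth connected quasi-projective variety of dimension at least $3$ is connected and has the same fundamental group \cite[Part~II, \S5.1]{GM}. Applying this $d-1$ times, starting from $V_\reg\times\CP^1$, gives (i).

For (ii), let $B=\prod_i|L_i|$, and for $s\in B$ let $C_s\subset V$ be the intersection of the corresponding divisors. For general $s$ this is a smooth connected curve of genus $g$. The set of $s$ for which $C_s$ meets the singular locus of $V$ has codimension at least $2$. Consider the pairs $(x,s)$ such that $x\in C_s\cap V_\reg$ and the differentials of the $d-1$ equations are dependent at $x$. As the $L_i$ are very ample, these pairs form a bundle over $V_\reg$ whose fiber is an irreducible determinantal variety. So the closure $\mathcal D\subset B$ of their image is irreducible.

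Suppose that $\mathcal D$ is a hypersurface. Then for some $i$ it meets every line in the direction of the factor $|L_i|$. A general such line is a general pencil of hyperplane sections of a smooth projective surface, so its singular members have one node and no other singularity \cite[\S2.1]{Voisin}. The group $\prod_i\mathrm{PGL}(H^0(L_i))$ acts transitively on $B$, so by \cite{Kleiman} a general such line also avoids any given subset of codimension~$2$. It follows that $C_s$ is a one-nodal curve for all $s$ in a dense open subset of $\mathcal D$. After shrinking this subset, these curves are all irreducible or all reducible.

The sections defining $X$ give a map $\CP^1\to B$, and by \cite{Kleiman} again a general one avoids any given subset of codimension~$2$. Thus, whatever the dimension of $\mathcal D$, every singular fiber of $f$ is one-nodal, and either none or all of them are reducible. If there were no irreducible singular fibers, all vanishing cycles would be null-homologous. The handle decomposition of $X$ would then give $b_1(X)\ge2g-1$, contrary to (i) and our assumption. This proves (ii).

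For (iii), let $h$ be the class of a point in $\CP^1$, and let $T_f=TV-\bigoplus_i L_i\boxtimes\OO(m_i)$, so that $TX=T_f+T\CP^1$. Then $\eu(X)=c_2(T_f)[X]+4-4g$, so $n=c_2(T_f)[X]$. Also $3\sigma(X)=p_1(T_f)[X]$. Since $h^2=0$, we have
\begin{gather*}
c_2(T_f)=c_2(T)+h\sum_i m_i\bigl(L_i-c_1(T)\bigr),\qquad
p_1(T_f)=p_1(T)-2h\sum_i m_iL_i,\\
[X]=L_1\cdots L_{d-1}+h\sum_i m_i\Pi_i .
\end{gather*}
Multiplying out gives (iii). Finally, $K_X=K_V+L+(\sum_i m_i-2)h$, which gives (iv).
\end{proof}

Minimality will be automatic in our range.

\begin{lemma}\label{minimal}
If $f\colon X\to\CP^1$ is a holomorphic Lefschetz fibration of genus $g\ge2$ and $p_g(X)>g(2g-2)$, then $X$ is minimal.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a regular fiber. Vanishing on a regular fiber imposes at most $g$ conditions on $H^0(K_X)$. Hence $K_X\sim(2g-2)\Sigma+D$ for an effective divisor $D$, and $D\cdot\Sigma=2g-2$. An exceptional curve $C$ would have $C\cdot\Sigma\ge1$, and so $D\cdot C\le-(2g-1)$. Then $C$ would occur in $D$ with multiplicity at least $2g-1$, which contradicts $D\cdot\Sigma=2g-2$.
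\end{proof}

By \emph{assigning a point of type $(j;a)$} we mean blowing up a point of $V_\reg$, with exceptional divisor $E$, and replacing $L_j$ by $L_j-aE$ and every other $L_i$ by $L_i-E$. The new variety is admissible, and $\pi_1(V_\reg)$ is unchanged. The numbers~\eqref{invariants} make sense whether or not the new bundles are very ample.

\begin{lemma}\label{points}
Assigning a point of type $(j;a)$ changes $K_V+L$ by $-(a-1)E$. It changes the other invariants by the following amounts:
\[
\begin{array}{c|cccc}
a & g & v_j & v_i\ (i\ne j) & v_j-v_i\\ \hline
2 & -1 & (-7,3) & (-6,2) & (-1,1)\\
3 & -3 & (-20,8) & (-24,8) & (4,0)\\
5 & -10 & (-64,24) & (-120,40) & (56,-16)
\end{array}
\]
On a surface $X$ as in Proposition~\ref{CI}, the class $E|_X$ has square $-m_j-a\sum_{i\ne j}m_i$.
\end{lemma}

\begin{proof}
Put $\xi=-E$. Then $\xi^d=-1$, and $\xi$ annihilates the pull-back of every class of positive degree. The blow-up adds $(1-\xi)(1+\xi)^d-1$ to the total Chern class of $V$. So $c(T)$ is multiplied by
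\[ \frac{(1-\xi)(1+\xi)^2}{1+a\xi}=1+(1-a)\xi+(a^2-a-1)\xi^2+\cdots, \]
and $p_1(T)$ changes by $(3-a^2)\xi^2$. Further, $\Pi_j$ changes by $\xi^{d-2}$, and $\Pi_i$ by $a\xi^{d-2}$ for $i\ne j$. By~\eqref{invariants}, the changes in $g$, $v_j$ and $v_i$ are
\[ -\tfrac12a(a-1),\qquad \bigl(-(3a^2-2a-1),\ a^2-1\bigr),\qquad \bigl(-a(a^2-1),\ \tfrac13a(a^2-1)\bigr). \]
The square of $E|_X$ is $\xi^2\sum_i m_i\Pi_i$.
\end{proof}

We will blow up in two situations, and in each we need to control how much positivity is lost.

\begin{lemma}\label{veryample}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $\nu\colon V\to U$ be a birational morphism of normal projective varieties. Let $D$ be an effective Cartier divisor on $V$ such that $\nu(D)$ is finite and $-D$ is $\nu$--very ample. Then there is a $k_0$ such that $k\nu^*N-D$ is very ample for all $k\ge k_0$ and \emph{all} very ample $N$ on $U$.
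\item Let $A$ be very ample on a projective variety $V$, let $\phi\colon V\to\CP^r$ be a surjective morphism, and put $H=\phi^*\OO(1)$ and $M=A+tH$, where $t\ge1$. Blow up at most $\binom{t-1+r}{r}$ general points of $V$, with exceptional divisors $E_l$. Then $uM-\sum_l a_lE_l$ is very ample whenever $u\ge6$ and $1\le a_l\le5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts rest on one observation. Suppose that $-D$ is very ample relative to $\nu\colon V\to U$, and that $\nu_*\OO(-D)\otimes N'$ is globally generated. Then $\nu$ and the sections of $\nu^*N'-D$ embed $V$ in the product of $U$ with a projective space. Hence $\nu^*(N'+N'')-D$ is very ample for every very ample $N''$ on $U$.

In (a), the ideal $\I=\nu_*\OO(-D)$ has some finite colength $c$. A subscheme of length $c$ in a projective space is cut out by forms of degree $c$ \cite[\S1.8]{Lazarsfeld}. So $\I\otimes cN$ is globally generated, and we can take $k_0=c+1$.

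In (b), call the points $x_l$ and put $y_l=\phi(x_l)$. The $y_l$ are general, so they impose independent conditions on forms of degree $t-1$. Therefore they are cut out by forms of degree $t$ \cite[\S1.8]{Lazarsfeld}, and there are forms $\delta_l$ of degree $t$ which vanish at all of these points except $y_l$. Let $Y$ be any subset of $\{x_l\}$. Consider the following sections of $M$: the products of a form vanishing at all the $y_l$ with a section of $A$, and the products $\delta_ls$ with $s\in H^0(A)$, where $s(x_l)=0$ if $x_l\in Y$. The first kind generates $M$ away from the fibers $\phi^{-1}(y_l)$, and the second kind generates $\I_Y\otimes M$ along those fibers. So $\I_Y\otimes M$ is globally generated. The ideal $\prod_l\mathfrak m_{x_l}^{a_l}$ is a product of five ideals of the form $\I_Y$, so the observation applies with $N'=5M$ and $N''=(u-5)M$.
\end{proof}

\section{Ball quotients with small polarizations}

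The goal of this section is to build the following variety.

\begin{thm}\label{key}
Let $\Gamma$ be a projective group. There are an admissible variety $V$ of dimension $r+2\ge38$ with $\pi_1(V_\reg)\cong\Gamma$, and constants $\kappa,\mu>0$, with the following property. For every even $q>0$ there are a very ample line bundle $A$ on $V$ and a surjective morphism $\phi\colon V\to\CP^r$ such that:
\begin{enumerate}[label=(\roman*)]
\item the general fiber $F$ of $\phi$ is a smooth, possibly disconnected, surface in $V_\reg$ with $3\sigma(F)=\eu(F)>0$;
\item $K_F\cdot A=\kappa\,q^{-2}\,\eu(F)$ and $A^2\cdot F=\mu\,q^{-4}\,\eu(F)$;
\item $A\equiv K_V$ mod $2$ on $V_\reg$.
\end{enumerate}
\end{thm}

The construction has three steps, one in each subsection. We embed a ball quotient in an abelian variety, we form a simply-connected quotient of their product, and we polarize it.

\subsection{A ball quotient in a product of cubic curves} \

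Let $\mathcal P\subset\CP^2$ be the nine flexes of a smooth cubic. The lines through pairs of flexes form the \emph{Hesse arrangement} $\ell_1,\dots,\ell_{12}$. We use the same letters for their linear equations. Each line contains three points of $\mathcal P$, and each point of $\mathcal P$ lies on four lines. The lines form four triangles, whose twelve vertices are the only other intersection points and are double points. Two lines meet in $\mathcal P$ exactly when they belong to different triangles, in which case we call them \emph{adjacent}.

Let $S$ be the blow-up of $\CP^2$ at $\mathcal P$, with line class $\ell$, exceptional curves $E_p$ and strict transforms $\tilde\ell_i$. Let $\pi\colon Z\to S$ be the normalization of $S$ in the field generated by the functions $y_{ij}=(\ell_i/\ell_j)^{1/3}$. Its Galois group is
\[ G=\Z_3^{12}/\langle(1,\dots,1)\rangle , \]
where $\gamma=(\gamma_i)$ multiplies $y_{ij}$ by $\omega^{\gamma_i-\gamma_j}$, with $\omega=e^{2\pi i/3}$. The branch locus $R$ consists of the $21$ curves $\tilde\ell_i$ and $E_p$. Their inertia groups are generated by the basis vector $\varepsilon_i$ and by $\varepsilon_p=\sum_{\ell_i\ni p}\varepsilon_i$, respectively. At each of the $48$ nodes of $R$ the two generators are independent, so the cover has the local form $(u,v)\mapsto(u^3,v^3)$ there. Hence $Z$ is smooth.

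This is one of Hirzebruch's ball quotients \cite{Hirzebruch}. We only need its Chern numbers. Rationally $K_Z=\pi^*(K_S+\frac23R)=\pi^*(5\ell-\sum_pE_p)$, so $c_1^2(Z)=16\,|G|$. The complement of $R$ and the smooth part of $R$ have Euler characteristics $18$ and $-54$. So $\eu(Z)=(18-\frac{54}3+\frac{48}9)\,|G|=\frac{16}3\,|G|$, and
\begin{equation}\label{ball}
3\sigma(Z)=\eu(Z)>0 .
\end{equation}

Let $C=\{x_0^3+x_1^3+x_2^3=0\}$ be the Fermat cubic. Three lines through a point of $\mathcal P$ satisfy a linear relation. After rescaling the coordinates, $(\ell_i^{1/3}:\ell_j^{1/3}:\ell_k^{1/3})$ is thus a rational map from $Z$ to $C$, and it is a morphism because $C$ has genus one. There are $36$ such triples of lines, and together they give a morphism
\[ \alpha\colon Z\to J=C^{36}. \]
It is $G$--equivariant, where $\gamma$ acts on the factor indexed by $\{i,j,k\}$ through the matrix $\mathrm{diag}(\omega^{\gamma_i},\omega^{\gamma_j},\omega^{\gamma_k})$. The next lemma is analogous to an embedding found by Bauer and Catanese for the complete quadrangle \cite{BC}.

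\begin{lemma}\label{embedding}
The map $\alpha$ is an embedding.
\end{lemma}

\begin{proof}
Let $f_p\colon S\to\CP^1$ be the projection from $p\in\mathcal P$. If $\ell_i$ contains the flexes $p,p',p''$, then $\tilde\ell_i+E_{p'}+E_{p''}$ is a fiber of $f_p$. The maps $f_p$, together with the blow-down to $\CP^2$, embed $S$. The blow-down is redundant, because the blow-up of $\CP^2$ at three non-collinear points is embedded in $(\CP^1)^3$ by its three projections. So the $f_p$ embed $S$ in $(\CP^1)^9$. Each $f_p\circ\pi$ factors through $\alpha$.

Let $z\in Z$ and $s=\pi(z)$. For adjacent lines $\ell_i,\ell_j$, the function $y_{ij}$ is the pull-back of a rational function on $J$, which is regular at $\alpha(z)$ whenever $\ell_i/\ell_j$ is finite at $s$.

The cotangent space at $z$ is spanned by covectors from $S$, which come from $J$, and by differentials of local equations of the ramification curves through $z$. We find such equations among the $y_{ij}$. If $s\in\tilde\ell_i$, take a flex $p\in\ell_i$, choosing the one with $s\in E_p$ if there is one. Let $\ell_j$ be another line through $p$. Then $\ell_i/\ell_j$ is a local equation of $\tilde\ell_i$ at $s$. If $s\in E_{p'}$, take a line $\ell_i$ through $p'$ with $s\notin\tilde\ell_i$, another flex $p\in\ell_i$, and another line $\ell_j$ through $p$. Then $\ell_i/\ell_j$ is a local equation of $E_{p'}$ at $s$. In both cases $y_{ij}$ is the desired equation at $z$. So $\alpha$ is an immersion.

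Now suppose that $\alpha(z')=\alpha(z)$. Then $\pi(z')=s$, so $z'=\gamma z$ for some $\gamma\in G$. We have $\gamma_i=\gamma_j$ whenever $\ell_i,\ell_j$ are adjacent and $\ell_i/\ell_j$ is finite and non-zero at $s$. Let $x\in\CP^2$ be the image of $s$. Each triangle has a side that misses $x$, so the lines missing $x$ are connected under adjacency. We may thus assume that $\gamma_i=0$ for all of them. If $x\notin\mathcal P$, then $\gamma$ is a combination of the $\varepsilon_i$ with $s\in\tilde\ell_i$. If $x=p\in\mathcal P$, then $\gamma_i$ takes a single value on the lines through $p$ with $s\notin\tilde\ell_i$, so $\gamma$ is a combination of $\varepsilon_p$ and the $\varepsilon_i$ with $s\in\tilde\ell_i$. In either case $\gamma$ fixes $z$.
\end{proof}

\begin{example}\label{first}
This already gives a holomorphic Lefschetz fibration of positive signature. Choose an origin in $C$, and a very ample bundle $\theta$ on the abelian variety $J$. Let $Z'\subset J$ be a component of the preimage of $\alpha(Z)$ under multiplication by $q$. It is an unbranched cover of $Z$ of some degree $\delta$. A general pencil in $|\theta|$ has $\delta q^{-4}(\alpha^*\theta)^2$ base points on $Z'$. Blowing them up gives a fibration of signature $\delta\bigl(\sigma(Z)-q^{-4}(\alpha^*\theta)^2\bigr)$, which is positive for large $q$. Its fundamental group is large, and we deal with this next.
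\end{example}

\subsection{Killing the fundamental group} \

Once we fix an origin in $C$, the group $G$ acts on $J$ by affine maps. Write $J_0$ for $J$ equipped with the linear part of this action. On the factor $\{i,j,k\}$ of $J_0$, the element $\gamma$ acts by $\omega^{\gamma_i+\gamma_j+\gamma_k}$, as one sees from its action on the holomorphic $1$--form of $C$. Put
\[ P=Z\times J_0,\qquad U=P/G . \]

The non-free locus of $G$ in $P$ has codimension at least $3$. Indeed, suppose that $\gamma\ne0$ has a fixed point in $Z$. By Lemma~\ref{embedding}, it acts non-trivially and with a fixed point on $J$, so it acts non-trivially on some factor of $J_0$. The exponents $\gamma_i+\gamma_j+\gamma_k$ of the four triples at one flex sum to zero mod $3$. So $\gamma$ acts non-trivially on at least two factors of $J_0$, as well as on $Z$.

The fundamental group of the free part of $U$ is the group of all lifts of elements of $G$ to the universal cover $\tilde Z\times\C^{36}$ of $P$. This group is
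\[ \Omega=H_1(J_0;\Z)\rtimes\Delta, \]
where $\Delta$ is the group of lifts of elements of $G$ to $\tilde Z$. Call a point of $P$ \emph{simple} if its stabilizer in $G$ has order $3$. We now argue as in Armstrong's theorem on orbit spaces \cite{Armstrong}.

\begin{lemma}\label{generate}
The group $\Omega$ is normally generated by the stabilizers of finitely many points of $\tilde Z\times\C^{36}$ that lie over simple points.
\end{lemma}

\begin{proof}
The group $\Delta$ is a quotient of $\pi_1(S\setminus R)$. Since $S$ is simply-connected, $\Delta$ is normally generated by meridians of the components of $R$. Such a meridian $\delta$ fixes a point $\tilde z\in\tilde Z$ over a smooth point of $R$. It therefore fixes $(\tilde z,0)$, which lies over a simple point.

Let $\lambda$ be one of two generators of the first homology of the factor $\{i,j,k\}$, and let $\delta$ be a meridian of $\tilde\ell_i$. It acts on this factor by $\zeta=\omega^{\pm1}$. So $\lambda\delta$ fixes $(\tilde z,(1-\zeta)^{-1}\lambda)$, which also lies over a simple point. These elements $\lambda\delta$ and the meridians normally generate $\Omega$.
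\end{proof}

We modify $P$ equivariantly over the orbits of these finitely many simple points. Let $x$ be one of them and let $\gamma$ generate its stabilizer. Write $T_xP=T_0\oplus T_1\oplus T_2$, where $\gamma$ acts on $T_w$ with weight $w$, that is, by $\omega^w$.

First blow up $x$. Near the exceptional divisor, the fixed locus of $\gamma$ consists of the strict transform of the old fixed locus and of the disjoint components $\PP(T_1)$ and $\PP(T_2)$, at least one of which is non-empty. Next blow up $\PP(T_1)$ and $\PP(T_2)$. A fixed component whose normal bundle is $N_1\oplus N_2$, split by weight, is replaced by the fixed components $\PP(N_1)$ and $\PP(N_2)$. The normal weights along $\PP(N_1)$ are $1$ and $2-1$, so they all equal $1$. Those along $\PP(N_2)$ are $2$ and $1-2$, so they all equal $2$ mod $3$. Finally blow up all these components. The resulting exceptional divisors are fixed pointwise by $\gamma$.

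Call the result $P'$, and let
\[ \nu\colon V_0=P'/G\longrightarrow U \]
be the induced map. It is an isomorphism over the complement of a finite set.

\begin{lemma}\label{simply}
The variety $V_0$ is admissible, and its smooth locus is simply-connected.
\end{lemma}

\begin{proof}
The non-free locus of $P'$ is the disjoint union of the new fixed divisors and a set of codimension at least $3$. Along the divisors the stabilizers act by complex reflections, so $V_0$ is smooth there. Hence $V_0$ is admissible.

The free part of $U$ is a Zariski open subset of the smooth locus of $V_0$, so the fundamental group of that locus is a quotient of $\Omega$. A small loop around the image of a fixed divisor over $x$ represents a generator of the stabilizer of a lift of $x$, and it bounds a disk in the smooth locus. By Lemma~\ref{generate}, the quotient is trivial.
\end{proof}

\subsection{The polarizations} \

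\noindent\textit{Proof of Theorem~\ref{key}.} We first treat the trivial group, with $V=V_0$ and $r=36$. For even $q>0$ define
\begin{align*}
\beta_q&\colon P\to J, & \beta_q(z,a)&=\alpha(z)-qa,\\
\iota_q&\colon P\to J_0\times J, & \iota_q(z,a)&=\bigl(a,\beta_q(z,a)\bigr).
\end{align*}
Both maps are $G$--equivariant, and $\iota_q$ is an embedding by Lemma~\ref{embedding}. So $\iota_q$ induces an embedding of $U$ in the variety $Y=(J_0\times J)/G$, which does not depend on $q$.

\step{A bundle on $Y$}
For each $p\in\mathcal P$ choose one triple of lines through $p$. Map the corresponding factor $C$ of $J$ to $\CP^1$ by $(x_0^3:x_1^3)$. These nine maps are $G$--invariant, so the sum of the pull-backs of $\OO(1)$ is a line bundle $\Psi$ on $J/G$. Since the ramification indices of $\pi$ are odd,
\[ \alpha^*\Psi=\pi^*\sum_p(\ell-E_p)\equiv\pi^*K_S\equiv K_Z \pmod 2 . \]
Fix a very ample bundle $\Theta$ on $Y$ which is the sum of $\Psi$ and twice some other bundle, and let $N_q$ be its restriction to $U$. This is very ample. As $q$ is even, $\beta_q$ and $(z,a)\mapsto\alpha(z)$ induce the same map on $H^1(J;\Z_2)$, and hence on the whole ring $H^*(J;\Z_2)$. Therefore
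\begin{equation}\label{parity}
N_q\equiv K_P \pmod 2 \quad\text{on } P .
\end{equation}

\step{The bundle $A$}
Since $P'\to P$ is a composition of equivariant blow-ups, there is an effective $G$--invariant exceptional divisor $D_0$ such that $-D_0$ is relatively ample. The divisor $D_1=K_{P'}-K_P$ is also effective, invariant and exceptional. For large $j$, the divisor $-(2jD_0+D_1)$ is relatively ample. Now $|G|$ times an invariant divisor is the pull-back of a Cartier divisor on $V_0$, and $|G|$ is odd. So some odd multiple of $2jD_0+D_1$ is the pull-back of an effective Cartier divisor $D$ on $V_0$ such that $-D$ is $\nu$--very ample. By Lemma~\ref{veryample}(a), there is an odd $k_0$, \emph{independent of $q$}, for which
\[ A=k_0\,\nu^*N_q-D \]
is very ample.

By~\eqref{parity}, the pull-back of $A$ to $P'$ is congruent to $K_P+D_1=K_{P'}$ mod $2$. Over $V_\reg$ the pull-back of $K_V$ is also congruent to $K_{P'}$, since the ramification indices are odd. For the quotient by a group of odd order, pull-back is injective on $\Z_2$--cohomology, by transfer. This proves (iii).

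\step{The fibers}
Let $\phi$ be the composition of $\nu$, the map $U\to J/G$ induced by $\beta_q$, and a finite surjection $J/G\to\CP^{36}$. The group $G$ acts faithfully on $J$. So a general fiber $F$ of $\phi$ lies in the free part of $U$, and is a disjoint union of copies of surfaces
\[ F_b=\{(z,a)\in P:\ \alpha(z)=qa+b\},\qquad b\in J . \]
Each $F_b$ is an unbranched cover of $Z$, so (i) follows from~\eqref{ball}.

Let $\theta$ be the class of $\Theta$ on $J_0\times\{b\}$. It is ample and independent of $b$ and $q$. On $F_b$, the class of $A$ is the pull-back of $k_0\theta$ under $(z,a)\mapsto a$. Multiplication by $q$ acts on $H^2(J;\Q)$ by $q^2$. So this class is also the pull-back of $k_0q^{-2}\alpha^*\theta$ under the covering $F_b\to Z$. Hence (ii) holds with
\[ \kappa=k_0\,\frac{K_Z\cdot\alpha^*\theta}{\eu(Z)},\qquad \mu=k_0^2\,\frac{(\alpha^*\theta)^2}{\eu(Z)} . \]
These are positive, because $\alpha^*\theta$ is ample and $5\ell-\sum_pE_p$ is effective and non-zero.

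\step{Other groups}
In general, let $Q$ be a smooth projective variety with $\pi_1(Q)\cong\Gamma$, and put $V=V_0\times Q$. Add to $A$ a very ample bundle on $Q$ that is congruent to $K_Q$ mod $2$. Compose $V\to\CP^{36}\times Q$ with a finite surjection onto $\CP^r$, where $r=36+\dim Q$. The new general fiber is a disjoint union of old ones, so (i)--(iii) still hold. \qed

\section{Proofs of Theorems~A and~B}

We will apply Proposition~\ref{CI} to a blow-up of the variety of Theorem~\ref{key}. We first choose the bundles $L_i$ so that the vectors $v_i$ lie on both sides of a given ray. We then assign multiple points, so that the genus takes the prescribed value and the differences of the $v_i$ generate the correct lattice. Positive combinations of the $v_i$ then cover all distant lattice points near the ray. The two lattices are
\[ \Lambda=\{(n,\sigma)\in\Z^2:\ 4\mid n+\sigma\},\qquad \Lambda_{\rm spin}=4\Z\oplus16\Z . \]
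The pair $(n,\sigma)$ of a holomorphic Lefschetz fibration lies in $\Lambda$. By Rokhlin's theorem it lies in $\Lambda_{\rm spin}$ if the total space is spin.

\smallskip
\noindent\textit{Proof of Theorem~B.} Take $V$, $\kappa$ and $\mu$ from Theorem~\ref{key}, and let $d=r+2$. Fix a real number $\rho\in(-\frac13,\frac13)$. We call $\sigma/n$ the \emph{ratio} of a vector $(n,\sigma)$ with $n>0$.

\step{Vectors on both sides of a ray}
Let $q$ be even, with $A$, $\phi$ and $F$ as in Theorem~\ref{key}. Put $H=\phi^*\OO(1)$ and $M=A+tH$, where $t>0$ is even. For an odd $k\ge7$, let
\[ L_1=\dots=L_{d-2}=6M,\qquad L_{d-1}=kM . \]
Then $v_1=\dots=v_{d-2}$, and $K_V+L\equiv K_V+A\equiv0$ mod $2$ on $V_\reg$.

We have $H^r=[F]$ and $H^{r+1}=0$, and the normal bundle of $F$ is trivial. So as $t\to\infty$, the four numbers
\[ c_2(V)M^{d-2},\qquad p_1(V)M^{d-2},\qquad K_VM^{d-1},\qquad M^d, \]
divided by $t^r\eu(F)$, tend respectively to
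\[ 1,\qquad 1,\qquad (d-1)\,\kappa\,q^{-2},\qquad \tbinom d2\,\mu\,q^{-4}. \]
By~\eqref{invariants} and~\eqref{classes}, the vectors $t^{-r}v_1$ and $t^{-r}v_{d-1}$ converge to vectors $w_+$ and $w_-$ with positive first coordinates. Moreover, the genus is a polynomial $g(t)$ of degree $r$ with positive leading coefficient.

Now let $q,k\to\infty$ with $k/q^2\to\lambda\in(0,\infty)$, and put $x=(d-1)\kappa\lambda$ and $y=\binom d2\mu\lambda^2$. In the parentheses of~\eqref{invariants}, every term involving one of the bundles $6M$ contributes zero in the limit. So the ratios of $w_+$ and $w_-$ tend to
\[ \rho_+(\lambda)=\frac{1-y}{3(1+x+y)},\qquad \rho_-(\lambda)=\frac{1-3y}{3(1+2x+3y)} . \]
We have $\rho_-<\rho_+$, because
\[ (1-y)(1+2x+3y)-(1-3y)(1+x+y)=x+4y+xy>0 . \]
Both functions tend to $\frac13$ as $\lambda\to0$, and to $-\frac13$ as $\lambda\to\infty$. Hence $\rho$ is their average for some $\lambda$. We can thus fix $q$, $k$, and a closed interval $I$ with $\rho$ in its interior, such that $I$ lies strictly between the ratios of $w_-$ and $w_+$.

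\step{Any large genus}
Given a large $g$, let $t$ be the least positive even integer with $g(t)\ge g+31$. Then $t\to\infty$ as $g\to\infty$, and $g(t)-g=O(t^{r-1})$. We assign general points of $V$ as follows.
\begin{itemize}
\item In the non-spin case, take one point of type $(1;2)$, one of type $(2;3)$, and $g(t)-g-4$ points of type $(4;2)$.
\item In the spin case, take one point of type $(1;5)$, one of type $(2;3)$, $s_1$ points of type $(4;3)$, and $s_2$ points of type $(4;5)$, where $3s_1+10s_2=g(t)-g-13$. Such $s_1,s_2\ge0$ exist since the right side is at least $18$.
\end{itemize}
From now on $V$, $L_i$ and $v_i$ refer to the result. There are $O(t^{r-1})$ assigned points, so for large $g$ the bundles $L_i$ are very ample by Lemma~\ref{veryample}(b). By Lemma~\ref{points}, the genus is now exactly $g$, and
\[ v_2-v_3=(4,0),\qquad v_1-v_3=\begin{cases}(-1,1)&\text{in the non-spin case,}\\(56,-16)&\text{in the spin case.}\end{cases} \]
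These two vectors are a basis of $\Lambda$ in the first case, and of $\Lambda_{\rm spin}$ in the second. In the spin case all multiplicities are odd, so $K_V+L$ is still even. Each $v_i$ has changed by $O(t^{r-1})$. So for large $g$, the interval $I$ lies strictly between the ratios of $v_{d-1}$ and $v_1+v_2+v_3$. We also take $g\ge2$ and $g>b_1(\Gamma)$, so that Proposition~\ref{CI} applies.

\step{All lattice points}
Fix such a $g$. Let $w=(n,\sigma)$ be a vector of $\Lambda$, or of $\Lambda_{\rm spin}$ in the spin case, with ratio in $I$. For $4\le i\le d-2$, put $m_i=1$ in the non-spin case and $m_i=2$ in the spin case. Write
\[ w=a\,(v_1+v_2+v_3)+b\,v_{d-1} \]
with $a,b$ real. Then $a,b\to\infty$ as $n\to\infty$, uniformly in $w$. Round them to even integers $a',b'$, and put
\[ w'=a'(v_1+v_2+v_3)+\sum_{i=4}^{d-2}m_iv_i+b'v_{d-1}. \]
By Proposition~\ref{CI}, $w'$ is realized by a fibration, which is spin in the spin case. So $w'$ lies in the same lattice as $w$. The difference $w-w'$ is bounded independently of $w$. Hence
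\[ w-w'=j_1(v_1-v_3)+j_2(v_2-v_3) \]
for bounded integers $j_1,j_2$. Set
\[ m_1=a'+j_1,\qquad m_2=a'+j_2,\qquad m_3=a'-j_1-j_2,\qquad m_{d-1}=b' . \]
For large $n$ all the $m_i$ are positive, and $\sum_im_iv_i=w$. Proposition~\ref{CI} now gives a holomorphic genus--$g$ Lefschetz fibration $X\to\CP^1$ with irreducible fibers, $n$ critical points, signature $\sigma$, and $\pi_1(X)\cong\Gamma$.

\step{Spin type}
In the spin case $\sum_im_i$ is even, so $X$ is spin by Proposition~\ref{CI}(iv). In the non-spin case there is a point of type $(4;2)$, and $m_4=1$. By Lemma~\ref{points}, its exceptional divisor gives a class of odd square on $X$.

\step{Conclusion}
We may assume that $\epsilon<\frac13$. Finitely many of the intervals $I$ cover $[-\frac13+\epsilon,\frac13-\epsilon]$. Take $g$ large enough for all of them, in both the spin and non-spin cases. Given $(e,\sigma)$ as in the theorem, put $n=e+4(g-1)$. Then $(n,\sigma)$ lies in $\Lambda$, and in $\Lambda_{\rm spin}$ if $16$ divides $\sigma$, and $|\sigma|/n\le\frac13-\epsilon$. So for large $e$ we obtain the required fibration. Its total space has $p_g\ge\chi_h-1\ge\frac e6-1$, so it is minimal for large $e$ by Lemma~\ref{minimal}. It is of general type because $p_g>0$ and $c_1^2=2e+3\sigma>0$. \qed

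\medskip
\noindent\textit{Proof of Theorem~A.} Apply Theorem~B with $\Gamma$ trivial and $\epsilon=\frac16$. The bound on the genus does not depend on $\sigma$. For a fixed $\sigma$, every sufficiently large $e\equiv-\sigma$ mod $4$ is realized. \qed

\section{Proofs of Corollaries~C and~D}

\noindent\textit{Proof of Corollary~C.} Let $W$ be a $4$--manifold as in the first statement. Since $b_2^+(W)$ is odd, $\eu(W)+\sigma(W)=2+2b_2^+(W)$ is divisible by $4$. If $W$ is spin, then $16$ divides $\sigma(W)$. So Theorem~B gives a simply-connected fibration $X$ with the Euler characteristic, signature and spin type of $W$. The two intersection forms are indefinite, with the same rank, signature and parity, so they are isomorphic. By Freedman \cite{Freedman}, $X$ is homeomorphic to $W$.

If $W$ is any closed smooth oriented simply-connected $4$--manifold, then $W\#_m(S^2\times S^2)$ satisfies these hypotheses, with $\epsilon=\frac16$, for all large $m$ of one parity. By Wall \cite{Wall}, it is stably diffeomorphic to the resulting $X$. \qed

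\medskip
\noindent\textit{Proof of Corollary~D.} A fibration with $n$ critical points and signature $\sigma$ has $K_f^2=2n+3\sigma$ and $\chi_f=\frac14(n+\sigma)$, which is positive for a semistable fibration with a singular fiber. Its slope is therefore
\[ 8+\frac{4\sigma}{n+\sigma}. \]
Rational slopes in $(6,9)$ correspond to rational values of $\sigma/n$ in $(-\frac13,\frac13)$. Given such a value $\rho$, choose $\epsilon>0$ with $|\rho|<\frac13-\epsilon$, and a large $g$. If $(n,\sigma)\in\Lambda$ has ratio $\rho$ and $n$ is large, then $e=n-4(g-1)$ and $\sigma$ satisfy the hypotheses of Theorem~B. This proves the first statement.

Conversely, consider any holomorphic Lefschetz fibration $X\to\CP^1$ of genus at least two. If $\sigma\le0$, its slope is at most $8$. Suppose that $\sigma>0$. The fiber is a non-zero class of square zero, so $b_2^-\ge1$ and $b_2^+\ge2$. Thus $X$ is neither rational nor ruled, and the BMY inequality gives $3\sigma\le\eu(X)<n$. So the slope is less than $9$. \qed

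\begin{remark}
The lower edge of our sector comes from the method. General pencils of high degree on a fixed surface have slopes tending to $6$, whereas hyperelliptic fibrations with irreducible fibers have slope $4-4/g$, the minimum allowed by the slope inequality \cite{Xiao}. We do not know which sectors between these two values are filled in a fixed genus.
\end{remark}

\begin{remark}
The genus in Theorem~B depends on $\epsilon$. Let $s_g$ be the supremum of the slopes of holomorphic genus--$g$ Lefschetz fibrations over $\CP^1$. Corollary~D shows that $s_g\to9$ as $g\to\infty$, and positive signature occurs in genus $g$ exactly when $s_g>8$. Two questions remain:

\smallskip
\noindent\textit{What is the least $g$ with $s_g>8$? Is $s_g<9$ for every $g$?}
\end{remark}

\end{document}
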